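# Dispersion for Schrödinger and Klein–Gordon equations with periodic potentials in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ we prove polynomial $L^1\to L^\infty$ decay, without energy cutoff, for the Schrödinger and Klein–Gordon equations with almost every periodic potential. This gives small-data scattering for high-power nonlinearities. On bounded energy intervals we find the optimal generic rates in the physical dimensions: $t^{-3/4}$ for $d=2$ and $t^{-7/6}$ for $d=3$. These rates follow from a jet transversality theorem for Bloch Hamiltonians. That theorem also shows that generic band functions are Morse and that generic band crossings obey the von Neumann–Wigner rule.

## 1. Introduction

Let $\Gamma\subset\mathbb R^d$ be a lattice, scaled so that $\mathbb T=\mathbb R^d/\Gamma$ has volume one. Let $H=H_V=-\Delta+V$, with $V$ real and $\Gamma$-periodic. We study $e^{-it\varphi(H)}$ for

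$$\varphi(E)=E\quad\text{(Schrödinger)},\qquad \varphi(E)=\sqrt E\quad\text{(Klein–Gordon)}.$$

In the second case the mass is absorbed in $V$ and we assume $\inf\operatorname{spec}H>0$.

Let $\Gamma^*$ be the dual lattice. Give $\mathbb T^*=\mathbb R^d/\Gamma^*$ its normalized measure, and put $\mathcal S=\{k\in\mathbb T^*:2k=0\}$. Let $H(k)$ be $H$ acting on functions with $\psi(x+\gamma)=e^{ik\cdot\gamma}\psi(x)$, normed in $L^2$ of a cell. Its eigenvalues are $E_1(k)\le E_2(k)\le\cdots$. Let $(e_q)_{q\in\Gamma^*}$ be the real orthonormal trigonometric basis of $L^2(\mathbb T)$, where $e_q$ has frequencies $\pm q$.

### Previous results

For $d=1$, Schrödinger dispersive estimates are due to Firsova [F], Cai [Ca] and Cuccagna [C1]. Cuccagna [C2] proved $t^{-1/3}$ decay for Klein–Gordon with generic mass. The recent periodic and limit-periodic estimates [DFY, BDFY] are also one-dimensional. For $d\ge2$ the spectrum is absolutely continuous [T], which gives local decay without a rate; see also the discussion in [KK]. To my knowledge, no $L^1\to L^\infty$ decay rate covering all energies was known for nonseparable periodic potentials.

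The obstacle is the geometry of the band functions. It is a long-standing conjecture that they are generically Morse; see [CdV, DKS]. Colin de Verdière [CdV] proved this for finitely many bands of small potentials when $d=2$. Klopp–Ralston [KR] proved that gap edges are generically simple, and Filonov–Kachkovskiy [FK] proved that they are isolated when $d=2$. Tao–Yang [TY] recently proved that gap edges are generically nondegenerate, in $L^\infty(\mathbb T)$ and for all $d\ge2$. These last three results concern global extrema. Dispersion requires control of higher derivatives at all quasimomenta, of band crossings, and of constants at high energy.

### New results

**Theorem A (all energies).** Let $d\ge2$, $V_0\in C^{d+10}(\mathbb T)$, $s>2d+10$ and $\varepsilon>0$. Put

$$V_\omega=V_0+\varepsilon\sum_{q\in\Gamma^*}\langle q\rangle^{-s}\omega_qe_q,$$

where the $\omega_q$ are independent and uniform in $[-1,1]$. Assume that $H=H_{V_\omega}\ge\mu>0$ for all $\omega$. For every $\sigma>d/2$ there are $\delta=\delta(d,s,\sigma)>0$ and $C_\omega$, with $\mathbb E\,C_\omega<\infty$, such that

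$$\|e^{-it\varphi(H)}H^{-\sigma}\|_{L^1(\mathbb R^d)\to L^\infty(\mathbb R^d)}\le C_\omega\langle t\rangle^{-\delta}\qquad(t\in\mathbb R).$$

The potential $V_0$ may be large, $\varepsilon$ arbitrarily small and $s$ arbitrarily large. For Schrödinger, positivity is arranged by adding a constant.

**Corollary.** Let $m$ be the least even integer greater than $d$. For almost every $\omega$ and every odd $p\ge p_0(d,s)$, the equations

$$iu_t=Hu\pm|u|^{p-1}u,\qquad u_{tt}+Hu=\pm u^p$$

have global solutions for all Cauchy data small in $W^{m,1}\cap W^{m,2}$. These solutions decay polynomially in $L^\infty$ and approach linear solutions in $W^{m,2}$.

Let $\mathcal X=C^\infty(\mathbb T;\mathbb R)$. Call a subset of $\mathcal X$ *thin* if it lies in a countable union of closed sets, each of which is Lebesgue-null in every translate of some finite-dimensional space of trigonometric polynomials. Thin sets are meagre. By Fubini, they are also null for every smooth random Fourier series with independent, absolutely continuous coefficients.

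**Theorem B (optimal rates).** Let $d\in\{2,3\}$, $\kappa_2=3/4$ and $\kappa_3=7/6$. For $V$ outside a thin set and every $\chi\in C_c^\infty(\mathbb R)$,

$$\|e^{-it\varphi(H)}\chi(H)\|_{L^1\to L^\infty}\le C_{V,\chi}\langle t\rangle^{-\kappa_d}.$$

For $\Gamma=\mathbb Z^d$ there is a nonempty open set of potentials on which, outside a thin set, a matching lower bound holds for some $\chi$ and all large $t$.

Let $E_0$ be an eigenvalue of $H(k_0)$ of multiplicity $\nu$. For $k$ near $k_0$, restrict $H(k)$ to the spectral subspace of its $\nu$ eigenvalues near $E_0$. In a smooth orthonormal basis this is a Hermitian matrix $h(k)$, the *local Hamiltonian*. Let $J^m_\nu$ be the space of $m$-jets of maps $\mathbb R^d\to\operatorname{Herm}(\nu)$. A subset of $J^m_\nu$ is *invariant* if it is preserved by conjugation with smooth unitary matrix functions. Transversality of $k\mapsto j^m_kh$ to an invariant submanifold does not depend on the basis.

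**Theorem C (transversality).** Let $d\ge1$, and fix countably many invariant submanifolds $\Sigma$ of the spaces $J^m_\nu$. For $V$ outside a thin set:

1. At every eigenvalue of multiplicity $\nu$ of $H(k_0)$ with $k_0\notin\mathcal S$, the map $k\mapsto j^m_kh$ is transverse at $k_0$ to each of the given $\Sigma\subset J^m_\nu$.
2. All eigenvalues at $k\in\mathcal S$ are simple. Elsewhere, multiplicity $\nu$ occurs locally on a submanifold of codimension $\nu^2-1$. So there are no crossings for $d\le2$, and only isolated conical double crossings for $d=3$.
3. Every critical point of every $E_n$ at which $E_n$ is simple is nondegenerate. In particular, for $d=2$ all band functions are smooth Morse functions.

The exponent in Theorem A is small, and I do not claim it is optimal. I do not prove the rates of Theorem B without an energy cutoff.

The common tool is an expansion of the second variation of $h$ under rapidly oscillating perturbations. Using such perturbations to prove infinite rank, and infinite rank to prove transversality, goes back to Henry [H]. See [U, GK] for related results on eigenvalue multiplicities.

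## 2. The second variation

Fix a potential $V$ and an eigenvalue $E_0$ of $H(k_0)$ of multiplicity $\nu$. Let the row $\Psi=\Psi_k=(\psi_1,\dots,\psi_\nu)$ be a smooth orthonormal basis as above, so that $H\Psi=\Psi h$. Smoothness in $k$ is understood after removing the factor $e^{ik\cdot x}$.

Let $\Pi_W$ be the corresponding spectral projection for $V+W$, and put

$$U=\Pi_W\Psi(\Psi^*\Pi_W\Psi)^{-1/2},\qquad h(V+W,k)=U^*(H+W)U.$$

This depends smoothly on $(W,k)\in C^0(\mathbb T)\times\mathbb R^d$. Let $X_W$ be the unique solution of

$$HX_W-X_Wh=(1-\Pi_0)W\Psi,\qquad \Pi_0X_W=0.\tag{2.1}$$

Then $U=\Psi-X_W+U_2+O(W^3)$, with $\Psi^*U_2=-\frac12X_W^*X_W$. Substitution gives

$$h(V+W)=h+\Psi^*W\Psi-\tfrac12(\Psi^*WX_W+X_W^*W\Psi)+O(W^3).\tag{2.2}$$

Consider functionals $Tf=\sum_{|\alpha|\le m}\operatorname{tr}(B_\alpha\partial_k^\alpha f(k_0))$ with $B_\alpha$ Hermitian. Call $T$ *admissible* if $T[h,Y]=0$ for every smooth matrix function $Y(k)$. This is automatic if $\nu=1$ or $m=0$.

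For admissible $T$, let $Q=TD_V^2h$, extended complex bilinearly. By (2.1),

$$X_{\bar W'}^*W\Psi-\Psi^*W'X_W=[h,X_{\bar W'}^*X_W].$$

Polarizing (2.2) therefore gives

$$Q(W,W')=-T\big(\Psi^*WX_{W'}+X_{\bar W'}^*W\Psi\big).\tag{2.3}$$

Define a kernel on $\mathbb R^d\times\mathbb R^d$ by

$$F=TF_k,\qquad F_k(x,y)_{ab}=\overline{\psi_a(x)}\psi_b(y)+\overline{\psi_a(y)}\psi_b(x).$$

For $\xi\in\Gamma^*\setminus\{0\}$, define differential operators $R_l=R_l(\xi)$ by

$$R_{-1}=0,\qquad R_0=|\xi|^{-2},\qquad |\xi|^2R_l-2i(\xi\cdot\nabla)R_{l-1}+[H,R_{l-2}]=0\quad(l\ge1).$$

They do not depend on $k$, and

$$R_l=|\xi|^{-2l-2}(2i\xi\cdot\nabla)^l+\text{terms of order less than }l.\tag{2.4}$$

Operators applied to $F$ always act in $y$.

**Lemma 1.** For smooth $V$, $a\in C(\mathbb T)$, every $p$, and integers $N\ge1$,

$$Q(ae^{-iN\xi\cdot x},e^{iN\xi\cdot x})=-\sum_{l\le p}N^{-l-2}\int_{\mathbb T}a(x)(R_lF)(x,x)\,dx+O(\|a\|_\infty N^{-p-1}).$$

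For $p=6$ it suffices that $V\in C^{10}$.

*Proof.* Put $W'=e^{iN\xi\cdot x}$ and $Z=W'\sum_{l\le p}N^{-l-2}R_l\Psi$. Since $HR_l\Psi-R_l\Psi h=[H,R_l]\Psi$, the recursion gives

$$HZ-Zh=W'\Psi+O(N^{-p-1})\quad\text{in }L^2.$$

Integration by parts gives $\Pi_0Z=O(N^{-p-1})$. The solution operator of (2.1) is bounded on $L^2$ and smooth in $k$. Hence $X_{W'}=Z+O(N^{-p-1})$, and the same holds for $k$-derivatives.

Use this also for $-\xi$, note that $\overline{R_l(-\xi)f}=R_l(\xi)\bar f$, and substitute in (2.3). For $p=6$ the computation uses at most six derivatives of $V$ and eight of $\Psi$. ∎

**Proposition 2.** Let $V$ be smooth and $T\ne0$ admissible. The form $Q$ has infinite rank in each of the following cases:

- (i) $k_0\notin\mathcal S$;
- (ii) $k_0\in\mathcal S$, $\nu=1$, and $T=P(\partial_k)|_{k_0}$ for a quadratic form $P$;
- (iii) $k_0\in\mathcal S$, $\Psi_{k_0}$ is real, and $Tf=\operatorname{tr}(Bf(k_0))$ with $B$ real symmetric.

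*Proof.* Suppose that $Q$ has finite rank. By (2.3), for smooth $W'$ the functional $Q(\cdot,W')$ is integration against a smooth function. Being symmetric and of finite rank, $Q$ then has a smooth kernel. So for smooth $a$, the left side in Lemma 1 is $O(N^{-\infty})$.

It follows that $(R_l(\xi)F)(x,x)=0$ for all $l,\xi,x$. By (2.4) and induction on $l$, the function $F(x,\cdot)$ vanishes to infinite order at $x$.

Next, $(H-E_0)^{m+1}\Psi=\Psi(h-E_0)^{m+1}=O(|k-k_0|^{m+1})$. Hence $(H-E_0)^{m+1}F=0$. By strong unique continuation [A], a solution of $(H-E_0)u=0$ that vanishes to infinite order at a point is zero. Applying this successively to $(H-E_0)^mF,\dots,F$ gives $F\equiv0$.

In case (iii), this contradicts the linear independence of the $\psi_a$. In case (ii), it contradicts

$$\int_{\mathbb T}F(x,x+\gamma)\,dx=2T\cos(k\cdot\gamma)=\pm2P(\gamma)\qquad(\gamma\in\Gamma).$$

In case (i), put $\hat f(k)=\int_{\mathbb R^d}\Psi_k(x)^*f(x)\,dx$ for real $f\in C_c^\infty$. Then $F=0$ gives

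$$T(\hat f\hat g^*+\hat g\hat f^*)=0\qquad\text{for all real }f,g\in C_c^\infty.$$

The vectors $\hat f(k_0)$ span $\mathbb C^\nu$, and translating $f$ by $\gamma$ multiplies $\hat f$ by $e^{-ik\cdot\gamma}$. Real combinations of these exponentials have arbitrary complex $m$-jets at $k_0$. Indeed, since $k_0\neq-k_0$, there is a trigonometric polynomial $P$ with the desired jet at $k_0$ and zero jet at $-k_0$; then use $P(k)+\overline{P(-k)}$.

Thus $\hat f$ and $\hat g$ have arbitrary $m$-jets at $k_0$. This forces $T=0$, a contradiction. ∎

## 3. Proof of Theorem C

**Lemma 3.** Let $Y$ be a finite-dimensional manifold. Let $\Phi(V,y)\in\mathbb R^c$ be smooth on a neighbourhood in $C^0(\mathbb T)\times Y$ of a point $(V_1,y_1)\in\mathcal X\times Y$. Suppose that $D_V^2(\ell\cdot\Phi)(V_1,y_1)$ has infinite rank for every $\ell\ne0$. Then, after shrinking the neighbourhood, $0$ is a regular value of $\Phi(V,\cdot)$ for all $V\in\mathcal X$ outside a thin set.

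*Proof.* Every smooth map $G(V,y)$ with finite-dimensional target has the following property.

(∗) *For $V$ outside a thin set, $D_yG$ is onto at every zero of $G(V,\cdot)$ at which $D_VG$ is onto.*

To see this, work near a point where $D_VG$ is onto. There it is already onto on a fixed finite-dimensional space $L$ of trigonometric polynomials. Restrict $V$ to a small closed neighbourhood and $y$ to a compact one. The potentials admitting a nonregular zero form a closed set. By the parametric Sard theorem, this set is null in every translate of $L$. Countably many such neighbourhoods suffice, which proves (∗).

Let $N=\dim Y+c$. For each tuple $q_1,\dots,q_N$, apply (∗) to

$$G(V,y,\ell)=\big(\ell\cdot D_V\Phi(V,y)e_{q_a}\big)_{a\le N},\qquad \ell\in S^{c-1}.$$

We have $N>\dim(Y\times S^{c-1})$. So for $V$ outside a thin set, none of these maps has a zero at which $D_VG$ is onto.

By the hypothesis and compactness of the sphere, for all $(V,y)$ near $(V_1,y_1)$ and all unit $\ell$, some tuple makes $D_VG$ onto. Hence, outside the thin set, $\ell\cdot D_V\Phi\ne0$ for all unit $\ell$. That is, $D_V\Phi$ is onto. Now apply (∗) to $\Phi$. ∎

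By separability, it suffices to prove Theorem C near each triple $(V_1,k_0,E_0)$.

For part 1, write $\Sigma=g^{-1}(0)$ locally, with $g$ a submersion, and let $\Phi(V,k)=g(j^m_kh(V,\cdot))$. For $\ell\ne0$, the functional $T=\ell\circ dg$ is nonzero. It is admissible, because the jet of $i[h,Y]$ is tangent to $\Sigma$ for every Hermitian $Y(k)$. The form $D_V^2(\ell\cdot\Phi)$ differs from $Q$ by a form of finite rank. So Proposition 2(i) and Lemma 3 apply.

Away from $\mathcal S$, part 2 follows by including among the $\Sigma$ the scalar matrices in $J^0_\nu$. Part 3 follows by including the jets in $J^1_1$ with zero gradient.

At $k_0\in\mathcal S$ the operator $H(k_0)$ is real, so we may take $h(V,k_0)$ real symmetric. Apply Lemma 3 and Proposition 2(iii) to $\Phi(V,E)=h(V,k_0)-E$. For $\nu\ge2$ the target has dimension greater than one, so generically there is no zero.

Finally, let $Y$ be a point. Apply Lemma 3 and Proposition 2(ii) to $d^2E_n(k_0)$, composed with local defining equations of the symmetric matrices of a given rank less than $d$. Generically none of these ranks occurs. ∎

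## 4. Proof of Theorem B

The map $h\mapsto\varphi(h)$ induces an equivariant diffeomorphism on the relevant jets, so Theorem C applies to $\varphi(h)$. An invariant semialgebraic set is a finite union of invariant submanifolds. If its codimension exceeds $d$, it is therefore generically avoided.

Put $v=(x-y)/t$. By the Bloch decomposition and a partition of unity, the kernel of $e^{-it\varphi(H)}\chi(H)$ is a finite sum of integrals

$$\int e^{-it(\varphi(E_n(k))-v\cdot k)}a(k;x,y)\,dk.\tag{4.1}$$

Each is supported in a small neighbourhood of a point where $E_n$ is simple or, for $d=3$, of a conical crossing. All bounds on amplitudes below are uniform in $x,y$, by periodicity.

### Simple eigenvalues

We use two classical facts.

- The jets of functions on $\mathbb R^d$ which, after subtracting the affine part, are not of type $A_1,\dots,A_{d+1}$ or (for $d=3$) $D_4^\pm$, form a semialgebraic set of codimension greater than $d$ [AGV].
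- Near a critical point of type $A_j$ or $D_4$, an oscillatory integral is $O(t^{-d/2+\beta})$, uniformly in small smooth deformations of the phase. Here $\beta=\frac12-\frac1{j+1}$ for $A_j$, and $\beta=\frac13$ for $D_4$ [D].

So generically only these types occur off $\mathcal S$. Points of $\mathcal S$ are critical because $E_n$ is even, and they are of type $A_1$ by Theorem C. Together with nonstationary phase for the remaining $v$, this bounds (4.1) by $Ct^{-\kappa_d}$.

### Conical crossings

Translate the crossing to $k=0$. Write $\varphi(h)=\tau+b\cdot\boldsymbol\sigma$, with $\boldsymbol\sigma$ the Pauli matrices. Choose linear coordinates in which $db(0)=I$, transforming $v$ accordingly. The eigenvalues are $\tau\pm|b|$, and the projections are $\frac12(1\pm b\cdot\boldsymbol\sigma/|b|)$.

In polar coordinates $k=r\theta$ the amplitude is smooth up to $r=0$. Up to a constant, the phase is $r\Theta$, with $\Theta$ smooth and

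$$\Theta(r,\theta,z)=\pm1+z\cdot\theta+O(r),\qquad z=\nabla\tau(0)-v.$$

If $|z|\le1/2$, integrate by parts twice in $r$. If $|z|\ge2$, integrate by parts twice in $k$, using that $r^{-2}$ is integrable. Both cases give $O(t^{-2})$.

For $1/2\le|z|\le2$, the function $\Theta(r,\cdot,z)$ has two nondegenerate critical points on $S^2$. They tend to $\theta_0\in\{z/|z|,-z/|z|\}$ as $r\to0$. Apply stationary phase on $S^2$, with error $O((tr)^{-2})$. Then (4.1) equals $O(t^{-2})$ plus two terms of the form

$$t^{-1}\int_0^{r_0}e^{-itS(r,z)}\,rA(r,z)\,dr.\tag{4.2}$$

Here $A$ is smooth, and $S$ is the corresponding critical value of $r\Theta$.

We claim that generically $\partial_r^jS(0,z)$, $1\le j\le4$, never vanish simultaneously. Vanishing for $j=1$ determines $z$ in terms of $\theta_0\in S^2$. For $j=2,3,4$,

$$\partial_r^jS(0,z)=d^j\tau(0)(\theta_0,\dots,\theta_0)+G_j,$$

where $G_j$ depends only on $\theta_0$, the $j$-jet of $b$, and the $(j-1)$-jet of $\tau$. For each $\theta_0$ these are three independent conditions. Taking the union over $\theta_0\in S^2$, the bad jets have codimension at least one among conical jets, hence at least four in $J^4_2$. The bad set is semialgebraic. It is invariant because the condition involves only the eigenvalues. This proves the claim.

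By compactness in $z$ and van der Corput's lemma [S, Ch. VIII], (4.2) is $O(t^{-5/4})$ when $r_0$ is small. Since $5/4>7/6$, the upper bound follows.

### Optimality

By Theorem C for $d=1$, there is a smooth potential $V^{(1)}$ whose first band $e(k)$ is simple and has a point $k_*\in(0,\pi)$ with $e''(k_*)=0\ne e'''(k_*)$. For $V=\sum_aV^{(1)}(x_a)$ we have $E_1=\sum_ae(k_a)$. Put $k^*=(k_*,\dots,k_*)$.

*The case $d=2$.* Let $w=(\cos\alpha,-\sin\alpha)$ with $\alpha\in[\pi/6,\pi/3]$. The equation $d^2E_1(k)w=0$ has the nondegenerate solution $k^*$. Moreover $d^3E_1(k^*)(w,w,w)$ has opposite signs at the two endpoints. By the implicit function and intermediate value theorems, every nearby potential has a point $k$ and a unit $w$ with

$$d^2E_1(k)w=0,\qquad d^3E_1(k)(w,w,w)=0.$$

Generically this point is of type $A_3$.

*The case $d=3$.* Let $\rho_k$ be the squared modulus of the normalized one-dimensional Bloch function. Its current is the constant $e'(k)/2$, so

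$$k\equiv\tfrac12e'(k)\int_0^1\rho_k^{-1}\,dx\pmod{2\pi}.$$

Differentiating at $k_*$ shows that $\partial_k\rho_k\not\equiv0$ there. So we can choose a smooth periodic $w$ such that $g(k)=\int w\rho_k$ satisfies $g(k_*)=0$ and $g'(k_*)=1$.

Adding $\eta\sum_{a<b}w(x_a)w(x_b)$ to $V$ adds $\eta\sum_{a<b}g(k_a)g(k_b)+O(\eta^2)$ to $E_1$. Hence, as $\eta\to0$,

$$\eta^{-1}d^2E_1(k^*+\eta y)\longrightarrow e'''(k_*)\operatorname{diag}(y)-I+\mathbf 1\mathbf 1^T,\qquad\mathbf 1=(1,1,1)^T,$$

locally in $C^1$. The limit meets the rank-one matrices transversally at $\mathbf 1\mathbf 1^T$, since diagonal forms restrict onto all quadratic forms on $\mathbf 1^\perp$. So an open set of potentials has a point of corank two. Generically it is of type $D_4$.

Both constructions are stable under small perturbations of the band function. They therefore apply to Klein–Gordon after adding a large constant $\mu$ to $V$, because $2\sqrt\mu(\sqrt{E_1+\mu}-\sqrt\mu)\to E_1$ smoothly.

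Let $k_1$ be the point found, and take $\chi=1$ on the first band. Let $f=\int a(k)\psi_k\,dk$, where $a$ is a small bump at $k_1$. This is a Schwartz function, and

$$\langle f(\cdot-\gamma),e^{-it\varphi(H)}\chi(H)f\rangle=\int|a|^2e^{ik\cdot\gamma-it\varphi(E_1)}\,dk.$$

Choose $\gamma\in\Gamma$ with $\gamma=t\nabla\varphi(E_1)(k_1)+O(1)$. The model integrals $\int e^{\pm ix^4}dx$ and $\iint e^{i(x^3\pm xy^2)}dx\,dy$ are nonzero. So the modulus is asymptotic to a positive multiple of $t^{-\kappa_d}$. ∎

## 5. Nondegeneracy with polynomial bounds

Quantitative unique continuation loses exponentially in the energy, which is too much for Theorem A. We replace it by an uncertainty principle.

**Lemma 4.** Let $d\ge2$, $\|V\|_{C^1(\mathbb T)}\le K$ and $E\ge0$. If $w\in W^{1,2}(\mathbb R^d)$ and $|\{w\ne0\}|\le1$, then

$$\|w\|_2\le C_K\langle E\rangle^{1/2}\|(H-E)w\|_{W^{-1,2}}.$$

*Proof.* Let $\Pi$ be the Fourier projection onto $\{||\xi|^2-E|\le4K+1\}$. Then

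$$\|(1-\Pi)w\|_2\le C\langle E\rangle^{1/2}\|(H-E)w\|_{W^{-1,2}}+\tfrac14\|w\|_2.$$

The Stein–Tomas theorem [S] states that $\|\hat w\|_{L^2(S^{d-1})}\le C\|w\|_p$ for $p=2(d+1)/(d+3)$. Rescale and integrate over the shell. For large $E$ this gives

$$\|\Pi w\|_2^2\le C_KE^{-1/(d+1)}\|w\|_p^2\le C_KE^{-1/(d+1)}\|w\|_2^2,$$

where the last step is Hölder's inequality. This proves the lemma for large $E$.

If the lemma fails for bounded $E$, there are $V_n,E^{(n)},w_n$ with $\|w_n\|_2=1$ and $(H_{V_n}-E^{(n)})w_n\to0$ in $W^{-1,2}$. Testing against $w_n$ shows that $w_n$ is bounded in $W^{1,2}$. Put $q=2+4/d$. Hölder's inequality, and the Gagliardo–Nirenberg inequality on each cell, give

$$1\le\|w_n\|_q^q\le C\sup_{\text{cells}}\|w_n\|_{L^2(\text{cell})}^{4/d}\,\|w_n\|_{W^{1,2}}^2.$$

After lattice translations, a subsequence of $w_n$ therefore has a nonzero weak limit. We may also assume that $E^{(n)}$ converges and $V_n$ converges uniformly. The limit is an $L^2$ eigenfunction of a periodic Schrödinger operator, contradicting absolute continuity [T]. ∎

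### Conventions

From now on $V=V_\omega$. The exponents $C,c>0$ depend only on $d$ and $s$, and may change from line to line. Constants in $\lesssim$ may depend on the fixed data of Theorem A, but not on $\omega$, $k$, $n$ or $M$. Quasimomenta range over a fixed bounded set. We write $\partial_j=\partial/\partial k_j$; in this section $\nabla$ acts in $x$.

Call $(\omega,k_0)$ *$M$-regular* for band $n$ if $n\le M$ and $E=E_n(k_0)$ is simple, at distance at least $1/M$ from the other eigenvalues. Call a quantity *moderate* if it is $\lesssim M^C$.

At an $M$-regular point, the Riesz projection formula and elliptic regularity give the following bounds, within a distance $\gtrsim M^{-C}$.

- Derivatives of $E$ and $\varphi(E)$ of bounded order in $(V,k)\in C^0\times\mathbb R^d$ are moderate.
- The normalized eigenfunction $\psi_k$ and its $k$-derivatives of bounded order are moderate in $C^{10}$ of a cell.
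- The solution operator of (2.1) and its $k$-derivatives are moderate. So is the remainder constant in Lemma 1 with $p=6$, when $T$ has bounded order and moderate coefficients.

Given $\eta\in(0,1)$, call a quantity *small* if it is $\lesssim M^C\eta^c$. We use three elementary rules.

- A function that is small in $L^2$ and moderate in $C^{l+1}$ is small in $C^l$.
- A periodic function that is moderate in $C^1$, and has small Fourier coefficients for $|q|\le\eta^{-1/2}$, is small.
- A bound $M^C(\lambda^c+\eta^c\lambda^{-C})$ becomes small when $\lambda$ is a sufficiently low positive power of $\eta$.

We also use

$$\int_{\text{cell}\,\cap\{|g|\le\lambda\}}|\nabla g|^2\lesssim\lambda\|g\|_{C^2}.\tag{5.1}$$

For real $g$, this follows by integrating $\nabla g\cdot\nabla g_\lambda$ by parts, where $g_\lambda$ is $g$ truncated at $\pm\lambda$. Vector-valued $g$ is treated componentwise.

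**Proposition 5.** Let $\rho=|\psi_k|^2$. At an $M$-regular point,

$$\max_j\Big(|\partial_j^2E|+\max_{1\le l\le9}\|\partial_j^l\rho\|_\infty\Big)\gtrsim M^{-C}.$$

*Proof.* Suppose the left side is at most $\eta<1$. We show that the number $1$ is small, which gives $\eta\gtrsim M^{-C}$. Fix $j$ and denote $\partial_j$ by a dot. Let $\eta^{1/2}\le\lambda\le1$. Fix a smooth $\zeta_0$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

*Step 1: the set where $\psi$ is small.* Suppose $|\psi_{k_0}(x)|\le2\lambda$, with $x$ in a fixed cell. Move $k_j$ by at most $t_0\approx M^{-C}\lambda^{1/5}$. Taylor's formula for $\rho$, with tenth-order remainder, gives $|\psi_k(x)|\lesssim M^C\lambda$ on this interval. The inequality $|f'(0)|\lesssim t_0^{-1}\sup|f|+t_0^4\sup|f^{(5)}|$ then yields

$$|\dot\psi|\lesssim M^C\lambda^{4/5}\quad\text{on }\{|\psi|\le2\lambda\}.\tag{5.2}$$

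*Step 2: the Wronskian is small.* This step is a quantitative form of the current identity of Tao–Yang [TY, §2]. The current $J=\operatorname{Im}(\bar\psi\nabla\psi)$ is periodic and divergence free, and $2\int_{\mathbb T}J_j=\dot E$. Where $\psi\ne0$, put $\vartheta=\operatorname{Im}(\dot\psi/\psi)$. Then $\vartheta-x_j$ is periodic, and

$$\dot J=\rho\nabla\vartheta+(\dot\rho/\rho)J.$$

Let $\zeta=\zeta_0(|\psi|/\lambda)$. Testing $\operatorname{div}\dot J=0$ against $\zeta(\vartheta-x_j)$ gives

$$\int\zeta\,\dot J\cdot\nabla\vartheta=\tfrac12\ddot E-\int(1-\zeta)\dot J_j-\int(\vartheta-x_j)\,\dot J\cdot\nabla\zeta.$$

By (5.2), $|\dot J|\lesssim M^C\lambda^{4/5}$ where $\zeta\ne1$, and $|\vartheta-x_j|\lesssim M^C\lambda^{-1/5}$ where $\nabla\zeta\ne0$. By (5.1), $\|\nabla\zeta\|_1\lesssim M^C\lambda^{-1/2}$. Hence

$$\int\zeta\rho|\nabla\vartheta|^2\lesssim M^C(\lambda^{1/10}+\eta\lambda^{-C}).$$

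Now use the identity

$$\psi\nabla\dot\psi-\dot\psi\nabla\psi=\psi^2\,\nabla\Big(\frac{\dot\rho}{2\rho}+i\vartheta\Big)$$

on $\{|\psi|\ge2\lambda\}$, and (5.2) on the complement. Since $\dot\rho$ is small in $C^1$, the Wronskian on the left is small in $L^2$. It is therefore small in $C^2$.

*Step 3: an almost locally constant phase.* Denote $x$-derivatives by subscripts, and put $[\alpha,\beta]=\psi_\alpha\dot\psi_\beta-\psi_\beta\dot\psi_\alpha$. For coordinate directions $a,b$,

$$\partial_{x_a}[0,b]=[a,b]+[0,ab].$$

The first term is antisymmetric in $a,b$ and the second is symmetric. So both are small in $C^1$.

If $X=[a,\beta]$ with $|\beta|=2$, then $\psi X=\psi_a[0,\beta]-\psi_\beta[0,a]$ is small in $C^1$. Hence $X^2\nabla\psi=X\nabla(\psi X)-\psi X\nabla X$ is small. With $P=(\psi,\nabla\psi)$, we conclude that $|P|\,[\alpha,\beta]$ is small whenever $|\alpha|\le1$ and $|\beta|\le2$.

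Where $P\ne0$, put $z=\langle P,\dot P\rangle/|P|^2$, with the inner product antilinear in the first slot. Then

$$\dot\psi_\beta-z\psi_\beta=|P|^{-2}\sum_{|\alpha|\le1}\overline{\psi_\alpha}\,[\alpha,\beta],$$

$$|P|^2z_a=\langle P_a,\dot P-zP\rangle+\langle P,\dot P_a-zP_a\rangle.$$

Let $\theta_j=\operatorname{Im}z$. Doing this for every $j$ gives a map $\theta$ into $\mathbb R^d$ with

$$\theta(x+\gamma)=\theta(x)+\gamma,\qquad|\nabla\theta|\lesssim M^C\eta^c\lambda^{-C}\quad\text{on }\{|P|\ge\lambda\}.\tag{5.3}$$

Here $\lambda$ is again a free parameter.

*Step 4: a localized quasimode.* Now let $\zeta=\zeta_0(|P|/\lambda)$. Fix $f\in C_c^\infty(\mathbb R^d)$ with $\|f\|_2=1$, whose support has disjoint $\Gamma$-translates. For $b$ in a cell, put

$$g_b=\zeta f(\theta-b),\qquad w_b=g_b\psi\in C^1_c(\mathbb R^d).$$

By (5.3), the translates of $\{w_b\ne0\}$ are disjoint, so this set has measure at most one. Also

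$$(H-E)w_b=-\operatorname{div}(\psi\nabla g_b)-\nabla g_b\cdot\nabla\psi.$$

Lemma 4 therefore gives $\|w_b\|_2^2\lesssim M^C\int|P|^2|\nabla g_b|^2$. Integrate in $b$, unfold, and use (5.1) for $P$ together with (5.3):

$$1-4\lambda^2\le\int_{\mathbb T}\zeta^2\rho\lesssim M^C\int_{\mathbb T}|P|^2\big(|\nabla\zeta|^2+\zeta^2|\nabla\theta|^2\big)\lesssim M^C(\lambda+\eta^c\lambda^{-C}).$$

Thus $1$ is small. ∎

**Proposition 6.** At an $M$-regular point with $|\partial_jE|\ge1/M$, there are $q,q'$ with $|q|,|q'|\lesssim M^C$ and

$$|D_V^2\partial_j^2\varphi(E)(e_q,e_{q'})|\gtrsim M^{-C}.$$

*Proof.* Suppose that these numbers are at most $\eta$ for all $|q|,|q'|\le1/\eta$. It suffices to show $\eta\gtrsim M^{-C}$.

Take $Tf=\partial_j^2(\varphi'(E)f)(k_0)$ in Section 2. Then

$$D_V^2\partial_j^2\varphi(E)=Q+\partial_j^2\big(\varphi''(E)\,D_VE\otimes D_VE\big).$$

Since $D_VE(W)=\int W\rho$, the last term is $O(M^CN^{-7})$ on the pair $(e^{i(q-N\xi)\cdot x},e^{iN\xi\cdot x})$. Put

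$$c_l(q,\xi)=\int_{\mathbb T}e^{iq\cdot x}(R_l(\xi)F)(x,x)\,dx.$$

Let $\xi$ range over a fixed finite subset of $\Gamma^*\setminus\{0\}$, chosen so that for each $l\le4$ the operators $(\xi\cdot\nabla)^l$ span all derivatives of order $l$. The $c_l$ are moderate for $l\le6$. So Lemma 1 with $p=6$ gives

$$\Big|\sum_{l\le4}N^{-l-2}c_l(q,\xi)\Big|\lesssim\eta+M^CN^{-7}\qquad\text{if }|q|+N|\xi|\le1/\eta.$$

Let $|q|\le\eta^{-1/2}$ and $l\le4$. If $c_0,\dots,c_{l-1}$ are small, then $|c_l|\lesssim M^C(N^6\eta^c+N^{-1})$, which is small for a suitable $N$. By induction, $c_0,\dots,c_4$ are small.

Hence $(R_lF)(x,x)$ is small for $l\le4$. By (2.4), all $y$-derivatives of $F$ of order at most four are small on the diagonal. With $E_0=E(k_0)$, it follows that

$$\int_{\mathbb T}\big((H-E_0)^2F\big)(x,x)\,dx=2T(E-E_0)^2=4\varphi'(E_0)(\partial_jE)^2$$

is small. The right side is $\gtrsim M^{-C}$, so $\eta\gtrsim M^{-C}$. ∎

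## 6. Proof of Theorem A

### Close eigenvalues are rare

**Lemma 7.** For every $k$ and $g>0$,

$$\mathbb P\big(E_{n+1}(k)-E_n(k)\le g\big)\lesssim n^Cg.$$

*Proof.* The sum $S(\omega)=E_1+\dots+E_n$ is the minimum of the trace of $H(k)$ over $n$-dimensional subspaces. So it is concave, and $O(n)$-Lipschitz in each coordinate.

Let $\psi_1,\psi_2$ be orthonormal eigenfunctions for $E_n,E_{n+1}$. The matrix $(\overline{\psi_a(x)}\psi_b(x))$ has rank at most one, so its traceless part has norm $\frac12(|\psi_1|^2+|\psi_2|^2)$. This traceless part thus has $L^2$ norm $\gtrsim1$. Its $C^1$ norm is $\lesssim n^C$, so it has a Fourier coefficient $\gtrsim n^{-C}$ at some $|q|\lesssim n^C$. For this $q$, the two eigenvalues of the compression of $\partial V_\omega/\partial\omega_q$ to $\operatorname{span}(\psi_1,\psi_2)$ differ by at least a deterministic $b\approx n^{-C}$.

Change $\omega_q$ by $\pm t$. As trial spaces use the first $n-1$ eigenfunctions together with one or the other eigenvector of this compression. If $E_{n+1}-E_n\le g$, we obtain

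$$\Delta_q:=2S(\omega)-S(\omega+t\mathbf e_q)-S(\omega-t\mathbf e_q)\ge tb-2g.$$

Take $t=3g/b$. We may assume $t\le1$, since otherwise the lemma is trivial. By concavity, $\Delta_q\ge0$ everywhere. Its integral over $\omega_q\in[-1,1]$ reduces to boundary terms of size $O(nt^2)$. Hence $\mathbb P(\Delta_q\ge g)\lesssim ng/b^2$. Sum over the possible $q$. ∎

### Degenerate points are rare

From now on $\mathbb P$ also includes a uniform choice of $k$ in a cube containing a fundamental cell of $\Gamma^*$.

**Lemma 8.** Fix $m\ge1$, $\Lambda\ge2$, a set of at most $\Lambda$ coordinates of $(\omega,k)$, and a measurable set $\mathcal G$. All derivatives and distances below refer to these coordinates. Suppose that at each point of $\mathcal G$:

- some derivative of the real function $f$ of order at most $m$ has modulus at least $1/\Lambda$;
- within distance $1/\Lambda$, $f$ is smooth and its derivatives of order at most $m+1$ are bounded by $\Lambda$.

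Then $\mathbb P(\mathcal G\cap\{|f|\le\eta\})\lesssim\Lambda^{m+1}\eta^{4^{-m}}$.

*Proof.* Put $\eta_l=\eta^{4^{-l}}$. We may assume $\eta_m<1/\Lambda$. At each point of the set in question there are $l<m$, a derivative $g$ of $f$ of order $l$, and a coordinate $y$, such that

$$|g|\le\eta_l,\qquad|\partial_yg|>\eta_{l+1}.$$

Fix one of these $O(\Lambda^m)$ choices. Divide each line in the direction $y$ into intervals of length $\eta_{l+1}/(2\Lambda)$. On an interval containing such a point, $|\partial_yg|\ge\eta_{l+1}/2$. So these points occupy length at most $4\eta_l/\eta_{l+1}$ in that interval. Their total probability is $\lesssim\Lambda\eta_l/\eta_{l+1}^2\le\Lambda\eta_m$. ∎

Fix $n$ and write $E=E_n$. We claim that

$$\mathbb P(\text{not $M$-regular})\lesssim n^C/M,\tag{6.1}$$

$$\mathbb P\big(\text{$M$-regular},\ \max_j|\partial_jE|\le\eta\big)\lesssim M^C\eta^c,\tag{6.2}$$

$$\mathbb P\big(\text{$M$-regular},\ |\partial_jE|\ge1/M,\ |\partial_j^2\varphi(E)|\le\eta\big)\lesssim M^C\eta^c.\tag{6.3}$$

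The first bound follows from Lemma 7. For the second, note that

$$\partial_{\omega_q}\partial_j^lE=\varepsilon\langle q\rangle^{-s}\int e_q\,\partial_j^l\rho.$$

The functions $\partial_j^l\rho$ are moderate in $C^1$. So Proposition 5 shows that, for some $j$, either $\partial_j^2E$ or one of these derivatives with $1\le l\le9$ and $|q|\lesssim M^C$ has modulus $\gtrsim M^{-C}$. Apply Lemma 8 to each $f=\partial_jE$, with $m=9$. The third bound follows from Proposition 6 and Lemma 8, with $m=2$.

Call a point *$M$-good* if it is $M$-regular and $\max_j|\partial_j^2\varphi(E)|\ge1/M$. Apply (6.3) with parameter $M_2=M^{c_2}$ and $\eta=1/M$. Apply (6.1) and (6.2) with parameter $M_1=M_2^{c_1}$ and $\eta=1/M_2$. For sufficiently small $c_1,c_2$ this gives

$$\mathbb P(\text{not $M$-good})\lesssim n^CM^{-c}.$$

Let $B_{n,M}(\omega)$ be the set of $k$ that are not $M$-good for band $n$. With these values of $C$ and $c$, the random variable

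$$Z(\omega)=1+\sum_n\ \sum_{M\text{ dyadic}}n^{-C-2}M^{c/2}|B_{n,M}(\omega)|$$

has finite expectation. After renaming the exponents,

$$|B_{n,M}(\omega)|\le Z(\omega)\,n^CM^{-c}\qquad\text{for all $n$ and all dyadic }M.\tag{6.4}$$

### The kernel

The kernel of $e^{-it\varphi(H)}H^{-\sigma}$ is $\sum_nK_n$, where

$$K_n(t,x,y)=\int_{\mathbb T^*}e^{-it\varphi(E_n(k))+ik\cdot(x-y)}E_n(k)^{-\sigma}u_{n,k}(x)\overline{u_{n,k}(y)}\,dk.$$

Here $u_{n,k}=e^{-ik\cdot x}\psi_{n,k}$ is periodic, and $|u_{n,k}|\lesssim n^C$.

Cover a fundamental cell by a grid of cubes of side $\approx M^{-C}$. On a cube containing an $M$-good point, some $|\partial_j^2\varphi(E_n)|$ is at least $1/(2M)$ throughout, and the amplitude is moderate in $C^1$. By van der Corput's lemma in $k_j$, such cubes contribute $O(M^C|t|^{-1/2})$ in total, uniformly in $x,y$.

The other cubes lie in $B_{n,M}$, and the cubes meeting the boundary of the cell have total measure $O(1/M)$. By (6.4),

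$$|K_n|\lesssim Zn^CM^{-c}+M^C|t|^{-1/2}.$$

Taking $M$ to be a low power of $|t|$, and using the trivial bound for $|t|\le1$, we get

$$|K_n|\lesssim Zn^C\langle t\rangle^{-c}.$$

Choose $\sigma'$ with $d/2<\sigma'<\min(\sigma,d/2+1)$. By Sobolev embedding,

$$\sum_nE_n(k)^{-\sigma'}|u_{n,k}(x)|^2\le\|H(k)^{-\sigma'/2}\|^2_{L^2\to L^\infty}\lesssim1.$$

Since $E_n\gtrsim n^{2/d}$, the Cauchy–Schwarz inequality gives $\sum_{n>N}|K_n|\lesssim N^{-2(\sigma-\sigma')/d}$. Therefore

$$\sum_n|K_n|\lesssim ZN^C\langle t\rangle^{-c}+N^{-2(\sigma-\sigma')/d}.$$

Taking $N$ to be a low power of $\langle t\rangle$ proves Theorem A. ∎

### Proof of the Corollary

This is the standard small-data argument. The operator $H^{m/2}$ maps $W^{m,1}$ to $L^1$, and it is an isomorphism from $W^{m,2}$ to $L^2$. So the operators

$$e^{-itH},\qquad\cos(t\sqrt H),\qquad H^{-1/2}\sin(t\sqrt H)$$

are uniformly bounded on $W^{m,2}$. By Theorem A with $\sigma=m/2$ and $\sigma=(m+1)/2$, they map $W^{m,1}$ to $L^\infty$ with norm $O(\langle t\rangle^{-\delta})$, for some $\delta=\delta(d,s)\in(0,1)$.

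Put $\|u\|_*=\sup_t\big(\|u(t)\|_{W^{m,2}}+\langle t\rangle^\delta\|u(t)\|_\infty\big)$. The Gagliardo–Nirenberg inequalities give

$$\|u_1\cdots u_p(t)\|_{W^{m,1}\cap W^{m,2}}\lesssim\langle t\rangle^{-(p-2)\delta}\prod_a\|u_a\|_*.$$

If $(p-2)\delta>1$, the Duhamel map is therefore a contraction on a small ball of this norm. The nonlinearity is integrable in time with values in $W^{m,2}$, which gives scattering. ∎
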